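\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\begin{document}

\title[Rational points of Hilbert schemes]{Hilbert schemes of projective space have 1 modulo $q$ rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $H=\Hilb_P(\P^n)$ be the Hilbert scheme of closed subschemes of $\P^n$ with Hilbert polynomial $P$ over a field $k$, and assume that it is not empty. R. Hartshorne \cite{Ha} proved that $H$ is connected, by joining its points with chains of rational curves. K. Pardue \cite{Pa} extended this to the schemes of graded submodules of a free module with a given Hilbert function; see also \cite{PS}. Connectedness is a statement about cohomology in degree $0$. We ask whether it is the first case of a vanishing theorem in all degrees, whose numerical form over $k=\F_q$ would be
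\begin{gather}\label{cong}
|H(\F_q)|\equiv 1 \pmod q .
\end{gather}

If $H$ is smooth, then \eqref{cong} follows from H. Esnault's theorem \cite{Es} that a trivial Chow group of $0$-cycles forces the Frobenius slopes in positive degree to be at least $1$. Smooth Hilbert schemes are exceptional, however: they are listed in \cite{SS}, whereas by R. Vakil \cite{Va} every singularity of finite type over $\Z$ occurs on some Hilbert scheme, up to smooth morphisms. On a singular scheme, chains of rational curves give no congruence. A triangle of lines has $3q$ rational points.

For constant $P$, one can obtain \eqref{cong} from P. Hall's enumeration principle \cite{Hal}. For Chow varieties, the congruence comes from the fact that the unitriangular group fixes a single effective cycle of given dimension and degree (G. Horrocks \cite{Ho}, W. Hu \cite{Hu}). On a Hilbert scheme, the fixed locus of this group is in general again a singular scheme of positive dimension. We know neither a printed formulation of the question for general $P$ nor an earlier answer to it.

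We answer it here by cutting $H$ into one point and finitely many cylinders. Say that a $k$-scheme $Z$ of finite type is \emph{cylindrical} if there are reduced closed subschemes
\[
Z_{\rm red}=Z_0\supset Z_1\supset\dots\supset Z_m=\emptyset
\]
and $k$-schemes $Y_a$ with $Z_a\setminus Z_{a+1}\cong Y_a\times\A^1$.

Let $S=k[x_0,\dots,x_n]$ have its standard grading, let $F$ be a graded free $S$-module of finite rank, and let $h:\Z\to\N$ be a function. We write $Q^h(F)$ for the projective scheme of graded submodules $M\subset F$ with $\dim M_d=h(d)$ for all $d$ (\cite{HS}).

\begin{thm}\label{thm:main}
Let $k$ be any field. Let $Q$ be either $Q^h(F)$, or the scheme of quotients with a given Hilbert polynomial of a direct sum of line bundles on $\P^n$, for instance $\Hilb_P(\P^n)$. If $Q$ is not empty, then it has a $k$-rational point $o$ such that $Q\setminus\{o\}$ is cylindrical.
\end{thm}

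The point $o$ is the lexicographic submodule. Counting the pieces gives

\begin{cor}\label{cor:count}
For $Q\ne\emptyset$ as in Theorem \ref{thm:main}, the class of $Q$ in the Grothendieck ring of varieties is $1$ modulo the class of $\A^1$. If $k=\F_q$, then $|Q(\F_q)|\equiv1 \pmod q$. In particular, the number of closed subschemes of $\P^n_{\F_q}$ with a given Hilbert polynomial, and the number of homogeneous ideals of $\F_q[x_0,\dots,x_n]$ with a given Hilbert function, are either zero or congruent to $1$ modulo $q$.
\end{cor}

The congruence does not come from a cancellation between cohomology groups. To see this we argue with localization sequences, as in the slope estimate of \cite{Es}, but with compact supports. Both for Betti cohomology with its mixed Hodge structure and for rigid cohomology with its Frobenius action, the K\"unneth formula (\cite{De}, \cite{Be}) gives
\[
H^i_c(Y\times\A^1)=H^{i-2}_c(Y)(-1).
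\]
The Hodge types $(a,b)$ of $H^*_c(Y)$ satisfy $a,b\ge0$ (\cite{De}), and its slopes are $\ge0$ (\cite{CLS}). Hence the compactly supported cohomology of a cylindrical scheme has Hodge types with $a,b\ge1$ and slopes $\ge1$. Over an algebraically closed field of characteristic $p$, it vanishes with coefficients $\Z/p$, by proper base change and $H^*_c(\A^1,\Z/p)=0$. Finally $H^i(Q)=H^i_c(Q\setminus\{o\})$ for $i>0$.

For a proper scheme, the part of rigid cohomology of slope $<1$ is rational Witt vector cohomology (\cite{BBE}, Theorem 1.1). By the Artin--Schreier sequence, the dimension of geometric \'etale cohomology with coefficients $\Z/p$ is the stable rank of Frobenius on the cohomology of $\sO$. We obtain

\begin{cor}\label{cor:van}
Let $Q$ be as in Theorem \ref{thm:main}, and let $i>0$.
\begin{enumerate}
\item If $k=\C$, then no Hodge type $(a,0)$ or $(0,b)$ occurs in $H^i(Q(\C),\Q)$. In particular all weights of this group are at least $2$.
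\item If $k$ is perfect of characteristic $p>0$, then all slopes of $H^i_{\rm rig}(Q)$ are at least $1$, one has $H^i(Q,W\sO_Q)\otimes\Q=0$, and Frobenius is nilpotent on $H^i(Q,\sO_Q)$.
\end{enumerate}
\end{cor}

The proof filters an ideal by the powers of one variable. This is the usual first step towards the theorem of F. Macaulay \cite{Ma}, and degenerations of this kind underlie \cite{Ha} and \cite{Pa}. Discarding the points moved by an additive group is the idea of \cite{Ho} and \cite{Hu}, and moving an ideal along a homomorphism to its quotient ring is the method of I. Peeva and M. Stillman \cite{PS}. What we add is an action of the additive group on entire strata, which in general does not come from a change of coordinates. It is built from a differential operator, and it reaches all the strata but one that changes of coordinates leave untreated.

\section{Proof of Theorem \ref{thm:main}}

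All the schemes in question are defined over the prime field, so we may assume that $k$ is perfect. Locally closed subsets carry their reduced structure. If a closed subset of $Z$ and its complement are cylindrical, then so is $Z$.

We use the following result of M. Haiman and B. Sturmfels (\cite{HS}, Theorem 1.1, Corollary 1.2 and Section 3). For a positively multigraded polynomial ring, the functor of homogeneous ideals whose quotient is locally free of prescribed rank in each degree is represented by a projective scheme. This scheme is closed in the product of the Grassmannians belonging to a suitable finite set of degrees. The result applies to $Q^h(F)$, since a graded submodule $M\subset F$ amounts to the bigraded ideal $M\oplus{\rm Sym}_S^{\ge2}F$ of ${\rm Sym}_S F$.

Grothendieck's scheme of quotients of $\widetilde F$ with Hilbert polynomial $P$ is a special case. Indeed, choose $D$ so large that $F_d=H^0(\widetilde F(d))$ for $d\ge D$, and that $\widetilde F$ and all the kernels of these quotients are $D$-regular. Put $h(d)=0$ for $d<D$ and $h(d)=\dim F_d-P(d)$ for $d\ge D$. Sheafification, and taking sections of the kernel in degrees $\ge D$, are then inverse isomorphisms between $Q^h(F)$ and Grothendieck's scheme. From now on $Q=Q^h(F)$.

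\begin{lem}\label{lem:ga}
Let $\G_a^s$ act without geometric fixed points on a reduced separated $k$-scheme $Z$ of finite type. Then $Z$ is cylindrical.
\end{lem}

\begin{proof}
Let $Z_a$ be the locus fixed by the first $a$ factors. Then $Z_s=\emptyset$, and the next factor acts on $Z_a\setminus Z_{a+1}$ without fixed points. So we may assume that $s=1$. By a theorem of M. Rosenlicht (\cite{Ro}; see \cite{Br} for a modern proof), an integral variety with a nontrivial action of $\G_a$ has a dense stable open subset isomorphic to some $Y\times\A^1$. The irreducible components of $Z$ are stable. We apply the theorem to the complement in one component of all the others, and conclude by noetherian induction.
\end{proof}

On a polynomial ring $A$, the divided derivatives $\partial^{(\alpha)}$ are defined by $f(x+\lambda)=\sum_\alpha\lambda^\alpha\partial^{(\alpha)}f(x)$. In every characteristic they satisfy
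\begin{gather}\label{leibniz}
\partial^{(\alpha)}(af)=\sum_{\beta\le\alpha}\partial^{(\alpha-\beta)}(a)\,\partial^{(\beta)}(f).
\end{gather}
If $f$ is homogeneous and $x^\alpha$ occurs in $f$, then $\partial^{(\alpha)}f$ is a nonzero constant.

\begin{lem}\label{lem:hom}
Let $A$ be a standard graded polynomial ring over a field, let $I,J\subset A$ be homogeneous ideals, and let $c\in\Z$. Assume that
\begin{enumerate}
\item $\partial^{(\beta)}I\subset J$ whenever $|\beta|<-c$,
\item there is an $e$ with $I_e\ne0$ and $J_{e+c}\ne A_{e+c}$.
\end{enumerate}
Then there is a nonzero $A$-linear map $I\to A/J$ of degree $c$.
\end{lem}

\begin{proof}
Consider the pairs $(\alpha,g)$ with $g\in A_{|\alpha|+c}$ and $g\,\partial^{(\alpha)}I\not\subset J$. One such pair is given by a monomial $x^\alpha$ occurring in an element of $I_e$, and any $g\in A_{e+c}\setminus J$. Choose a pair with $|\alpha|$ minimal.

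We claim that $g\,\partial^{(\beta)}I\subset J$ if $|\beta|<|\alpha|$. For $|\beta|+c<0$ this is the first assumption. For $|\beta|+c\ge0$, the form $g$ lies in the ideal generated by $A_{|\beta|+c}$, and $A_{|\beta|+c}\cdot\partial^{(\beta)}I\subset J$ by minimality. Now \eqref{leibniz} gives
\[
g\,\partial^{(\alpha)}(af)\equiv a\,g\,\partial^{(\alpha)}(f)\pmod J
\qquad(a\in A,\ f\in I).
\]
Thus $f\mapsto g\,\partial^{(\alpha)}f$ is the required map.
\end{proof}

We shall reduce from modules to ideals, and from $n+1$ variables to $n$, by the same argument. Accordingly we write $F=\bigoplus_{j\ge0}Ae_j$ in one of two ways.
\begin{itemize}
\item[(I)] $A=S$, and $e_0,\dots,e_r$ is a homogeneous basis of $F$ with $\deg e_0\ge\dots\ge\deg e_r$.
\item[(II)] $F=S$, $n\ge1$, $A=k[x_1,\dots,x_n]$, and $e_j=x_0^j$ for all $j\ge0$.
\end{itemize}
In both cases $A$ has at least one variable, and the $F^j=\bigoplus_{l\ge j}Ae_l$ are $S$-submodules of $F$. We use the same letters after extension of scalars. A point $M$ of $Q$ determines homogeneous ideals $I^{(j)}\subset A$ by
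\[
\gr^jM=(M\cap F^j)/(M\cap F^{j+1})=I^{(j)}e_j\subset Ae_j=\gr^jF .
\]
Each $\gr^jM$ and each $\gr^jF$ is an $S$-module; in case (II), $x_0$ acts on it by zero. In that case $I^{(j)}\subset I^{(j+1)}$. Therefore, in both cases, the subspace $\gr M=\bigoplus_jI^{(j)}e_j$ of $F$ is again a point of $Q$.

The \emph{type} of $M$ is the function $\tau(j,d)=\dim(\gr^jM)_d$. Only finitely many types occur. Indeed, replacing all $I^{(j)}$ by their initial ideals for one monomial order gives a monomial submodule of the same type, and $Q$ contains finitely many monomial submodules because its points are determined by finitely many degrees.

The functions $\dim(M\cap F^j)_d$ are upper semicontinuous on $Q$. Choose finitely many of them which distinguish the types. On a level set of their sum each of them is locally constant. So $Q$ has a finite filtration by closed subsets whose successive differences are the loci $Q_\tau$ of the different types. On the reduced scheme $Q_\tau$, the $(M\cap F^j)_d$ are subbundles compatible with base change, and $M\mapsto\gr M$ is a morphism
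\[
\pi:Q_\tau\longrightarrow Q_\tau^0=\{M\in Q_\tau: M=\gr M\}.
\]

We call $(i,j)$ an \emph{inversion} of $\tau$ if $i<j$ and there is a $d$ with
\begin{gather}\label{inv}
\tau(i,d)>0\quad\text{and}\quad\tau(j,d)<\dim(Ae_j)_d .
\end{gather}

\begin{prop}\label{prop:inv}
If $\tau$ has an inversion, then $Q_\tau$ is cylindrical.
\end{prop}

\begin{proof}
Let $B\subset Q^0_\tau$ be an integral affine locally closed subscheme, with generic point $\eta$. By noetherian induction on $Q^0_\tau$, it suffices to show that $\pi^{-1}(B)$ is cylindrical after shrinking $B$.

In case (II), consider the closed condition
\begin{gather}\label{star}
\partial^{(\beta)}I^{(i)}\subset I^{(i+|\beta|)}\quad\text{for all $i$ and $\beta$.}
\end{gather}
The group $\G_a^n$ acts on $S$ by $x_0\mapsto x_0$ and $x_l\mapsto x_l+\lambda_lx_0$ for $l\ge1$. It preserves the $F^j$ and acts trivially on the $\gr^jF$, so it acts on $\pi^{-1}(B)$. It sends $f\in S$ to $\sum_\beta\lambda^\beta x_0^{|\beta|}\partial^{(\beta)}f$. A geometric fixed point $M$ is therefore stable under all the operators $x_0^{|\beta|}\partial^{(\beta)}$, and so satisfies \eqref{star}. If \eqref{star} fails at $\eta$, we shrink $B$ so that it fails everywhere, and Lemma \ref{lem:ga} applies.

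Thus in case (II) we may assume \eqref{star} at $\eta$. Some $I^{(i)}$ contains a nonzero form, of degree $e$ say, and \eqref{star} gives $I^{(j)}=A$ for $j\ge i+e$. Hence $\tau$ has finitely many inversions. This is also true in case (I). Fix an inversion $(i,j)$ with $j-i$ maximal, and let $\sD$ be the set of degrees $d$ satisfying \eqref{inv}. No pair $(i,j')$ with $j'>j$ is an inversion, nor is any pair $(i',j)$ with $i'<i$. Consequently, for every $M$ of type $\tau$,
\begin{align}
F^{j+1}_d\subset M_d&\quad\text{if }\tau(i,d)>0,\label{low}\\
M_d\subset F^i_d&\quad\text{if }d\in\sD.\label{high}
\end{align}

We apply Lemma \ref{lem:hom} at $\eta$ to $I^{(i)}$ and $I^{(j)}$, with $c=\deg e_i-\deg e_j$. Its second assumption is \eqref{inv}. The first one is empty in case (I), where $c\ge0$. In case (II), where $-c=j-i$, it follows from \eqref{star} and $I^{(i+|\beta|)}\subset I^{(j)}$. We get a nonzero $S$-linear map of degree zero
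\[
\varphi:\gr^iM\longrightarrow\gr^jF/\gr^jM
\]
at $\eta$. After shrinking $B$, it extends over $B$ and is nonzero at every point. Its source and target depend only on $\gr M$, so we may pull it back to $\pi^{-1}(B)$. In a degree $d\notin\sD$, its source or its target is zero.

For $m\in M\cap F^i$ write $[m]$ for its class in the source, and for $u\in F^j$ write $\bar u$ for its class in the target. Over $\G_a\times\pi^{-1}(B)$, with coordinate $t$ on $\G_a$, define
\[
M^t_d=\{m+u:\ m\in M_d,\ u\in F^j_d,\ \bar u=t\varphi[m]\}
\quad\text{for }d\in\sD,
\]
and $M^t_d=M_d$ for $d\notin\sD$. The definition makes sense by \eqref{high}.

Let $d\in\sD$. If an element $m+u$ of $M^t_d$ lies in $F^{i+1}$, then $[m]=0$, since $j>i$. So $\bar u=0$, and $u\in M_d$ by \eqref{low}. Thus $M^t_d\cap F^{i+1}=M_d\cap F^{i+1}$. Moreover $M^t_d$ lies in $F^i_d$, and has the same image in $\gr^iF$ as $M_d$. It follows that $M^t_d$ has the same graded pieces as $M_d$. In particular it is a subbundle of rank $h(d)$.

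Next we check that $xM^t_d\subset M^t_{d+1}$ for each variable $x$ of $S$. This is clear if neither $d$ nor $d+1$ lies in $\sD$. There are three other cases.
\begin{itemize}
\item Both lie in $\sD$. Then $\overline{xu}=x\bar u=tx\varphi[m]=t\varphi[xm]$, so $xm+xu\in M^t_{d+1}$.
\item Only $d$ lies in $\sD$. As $A$ has a variable, $\tau(i,d)>0$ implies $\tau(i,d+1)>0$. Since $d+1\notin\sD$, we have $(\gr^jM)_{d+1}=(\gr^jF)_{d+1}$. Together with \eqref{low} this gives $F^j_{d+1}\subset M_{d+1}$. Hence $xm+xu\in M_{d+1}=M^t_{d+1}$.
\item Only $d+1$ lies in $\sD$. A variable of $A$ acts injectively on $F/F^i$, so \eqref{high} in degree $d+1$ gives $M_d\subset F^i$. As $\varphi$ vanishes in degree $d$, every $m\in M_d$ satisfies $\varphi[xm]=x\varphi[m]=0$. Hence $xm\in M^t_{d+1}$.
\end{itemize}

Therefore $(t,M)\mapsto M^t$ is a morphism $\G_a\times\pi^{-1}(B)\to Q$. Its source is reduced and $\gr M^t=\gr M$, so it factors through $\pi^{-1}(B)$. We have $M^0=M$, and $[m+u]=[m]$ gives $(M^t)^{t'}=M^{t+t'}$. So this morphism is an action of $\G_a$.

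Suppose that $M^t=M$ at a geometric point. Then every $u$ occurring in the definition lies in $M\cap F^j$, so $t\varphi$ vanishes in the degrees $d\in\sD$. Thus $t\varphi=0$ and $t=0$. The action has no fixed point, and Lemma \ref{lem:ga} applies.
\end{proof}

\begin{lem}\label{lem:packed}
At most one type $\tau$ has no inversion. If it occurs, put $h_j(e)=\tau(j,e+\deg e_j)$. Then
\[
Q_\tau\cong\prod_jQ^{h_j}(A)_{\rm red},
\]
where $Q^{h_j}(A)$ parametrizes ideals of $A$, and all but finitely many factors are equal to ${\rm Spec}\,k$.
\end{lem}

\begin{proof}
If there is no inversion, then in each degree $d$ there is an index $j$ with
\begin{gather}\label{sandwich}
F^{j+1}_d\subset M_d\subset F^j_d .
\end{gather}
Hence $h$ determines $\tau$, and $M=\bigoplus_jI^{(j)}e_j$ for all $M\in Q_\tau$.

Conversely, let $I^{(j)}$ be any ideals with the Hilbert functions $h_j$. In case (I) the sum $\bigoplus_jI^{(j)}e_j$ is a submodule. In case (II) we need $I^{(j)}\subset I^{(j+1)}$. If $I^{(j)}_e\neq0$, then $\tau(j,e+j+1)>0$. Since $(j,j+1)$ is not an inversion, $I^{(j+1)}_e=A_e$, as required. For the same reason $I^{(l)}_0=A_0$ for all $l>e+j$. So either $h=0$ and all the ideals are zero, or almost all of them are the unit ideal. The morphisms $M\mapsto(I^{(j)})_j$ and $(I^{(j)})_j\mapsto\bigoplus_jI^{(j)}e_j$ are inverse to each other.
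\end{proof}

We can now prove Theorem \ref{thm:main}. Let $Q\ne\emptyset$. The group $CH_0(Y\times\A^1)$ is zero (\cite{Fu}, Proposition 1.9). By localization, so is $CH_0$ of any cylindrical scheme. The projective scheme $Q$ has a $0$-cycle of positive degree, so it is not cylindrical. By Proposition \ref{prop:inv}, the type $\tau$ without inversion must occur. The locus $Q_\tau$ is closed by \eqref{sandwich}, and its complement is cylindrical.

If $Q_1\setminus\{o_1\}$ and $Q_2\setminus\{o_2\}$ are cylindrical, then so is the complement of $(o_1,o_2)$ in $Q_1\times Q_2$. Indeed it is the union of the open subset $(Q_1\setminus\{o_1\})\times Q_2$ and the closed subset $\{o_1\}\times(Q_2\setminus\{o_2\})$. By Lemma \ref{lem:packed}, the theorem for $Q$ thus follows from the theorem for ideals of $A$.

Case (I) reduces us to ideals of $S$, and case (II) removes one variable at a time. A homogeneous ideal of a polynomial ring in one variable is determined by its Hilbert function, so the induction ends with a single rational point. By \eqref{sandwich}, the point $o$ so obtained is spanned in each degree by an initial segment of monomials, ordered first by decreasing index $j$ of the basis vector and then lexicographically. \qed

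\section{Comments}

Neither Macaulay's theorem nor the connectedness theorems of \cite{Ha} and \cite{Pa} were used, and Theorem \ref{thm:main} contains them. Corollary \ref{cor:count} also gives a counting form of Macaulay's bound. Fix $d$ and $0\le a\le\dim S_d$, and let $N(b)$ be the number of subspaces $W\subset S_d$ over $\F_q$ with $\dim W=a$ and $\dim S_1W=b$. Let $b_0$ be the least $b$ with $N(b)\neq0$. For $b_0\le b\le\dim S_{d+1}$, consider the ideals which vanish below degree $d$, have dimensions $a$ and $b$ in degrees $d$ and $d+1$, and contain all forms of higher degree. Each $W$ with $\dim S_1W\le b$ gives a Grassmannian of such ideals, and a Grassmannian has $1$ modulo $q$ points. Hence $\sum_{b'\le b}N(b')\equiv1$, that is,
\[
N(b_0)\equiv1\pmod q,\qquad N(b)\equiv0\pmod q\quad\text{for }b>b_0 .
\]

There is a similar consequence for the scheme $H_{d,g}$ of locally Cohen--Macaulay curves in $\P^3$ of degree $d\ge1$ and arithmetic genus $g$:
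\begin{gather}\label{curves}
|H_{d,g}(\F_q)|\equiv0\pmod q\quad\text{if }g<(d-1)(d-2)/2 .
\end{gather}
To prove it we use Hall's argument \cite{Hal}. Let $L$ be a finitely generated module of infinite length over a noetherian local ring $(R,\mathfrak m)$ with finite residue field $\kappa$, and let $a_c(L)$ be the number of its submodules of colength $c$. M\"obius inversion over the subspaces of $L/\mathfrak mL$ gives, for $c\ge1$,
\[
\sum_{\mathfrak mL\subset L'\subset L}(-1)^s|\kappa|^{s(s-1)/2}\,a_{c-s}(L')=0,
\qquad s=\dim_\kappa L/L' .
\]
By induction $a_c(L)\equiv1$ modulo $|\kappa|$. The generating series of the subsheaves of finite colength in a nonzero ideal sheaf on $\P^3$ is therefore congruent modulo $q$ to the zeta function of $\P^3$, hence to $1/(1-t)$. Removing the embedded and isolated points from a subscheme of dimension one now gives
\[
|\Hilb_{dt+1-g}(\P^3)(\F_q)|\equiv\sum_{g'\ge g}|H_{d,g'}(\F_q)|\pmod q .
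\]
For $g\le(d-1)(d-2)/2$, this Hilbert scheme contains the union of a plane curve and some points, so the left side is $1$ modulo $q$. Subtracting the congruences for $g$ and $g+1$ yields \eqref{curves}.

The polynomial ring cannot be replaced by any ring satisfying Macaulay's theorem. Take $q$ odd and $R=\F_q[x,y,z]/(x^2,y^2,z^2)$, and consider the ideals of dimensions $0,1,2,1$ in degrees $0,1,2,3$. Multiplication by a nonzero form $ax+by+cz$ from $R_1$ to $R_2$ has rank at least $2$ and determinant $\pm2abc$. So these ideals are parametrized by the triangle $abc=0$, and there are $3q$ of them. The derivatives used in Lemma \ref{lem:hom} do not act on $R$. The grading matters as well, since multigraded Hilbert schemes can be disconnected (\cite{Sa}).

Our argument sees only the reduced scheme $Q_{\rm red}$, through its strata. It does not decide whether the coherent groups $H^i(Q,\sO_Q)$ themselves vanish for $i>0$.

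\end{document}
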